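\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\hm}{\hat m}
\newcommand{\ep}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\title{Prescribed singularities and density of blow-up data\\ for the unforced IPM equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
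\begin{document}
\maketitle

\begin{abstract}
Zheng and Dai recently constructed smooth solutions of the unforced incompressible porous media equation on $\T^2$ that blow up in finite time. We prove blow-up from compactly supported smooth data in every dimension $d\ge2$, on $\R^d$, on tori, in channels and in smooth bounded domains. The singularity can be placed at any interior point of any smooth background, after any sufficiently short time, by a perturbation that is small in $H^s$, $s<d/2+1$. On $\R^d$ the data that blow up are dense in every Sobolev space. On the torus and in the channel, every stratification with heavier fluid somewhere on top is a $C^\infty$ limit of data that blow up, on the optimal logarithmic time scale. We prescribe the singular density and solve backward in time. The main tool is a polynomial bound for all Sobolev norms under a one-sided condition on the pressure Hessian.
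\end{abstract}

\tableofcontents

\section{Introduction: results and identities}

Let $d\ge2$, and let $\Omega$ be $\R^d$, $\T^d$, the channel $\T^{d-1}\times(-1,1)$, or a bounded domain with smooth boundary. Write $\PP$ for the orthogonal projection of $L^2(\Omega;\R^d)$ onto the divergence-free fields tangent to $\partial\Omega$. The incompressible porous media (IPM) equation is
\begin{equation}\label{ipm}
 \partial_t\rho+u\cdot\nabla\rho=0,\qquad u=-\PP(\rho e_d).
\end{equation}
A solution is \emph{smooth} on a time interval if it is continuous there with values in every $H^n(\Omega)$.

\begin{definition}\label{def:blow}
A smooth solution on $[0,T)$ \emph{blows up at $(T,x_*)$} if the following hold.
\begin{enumerate}
\item[(i)] There is a particle trajectory $\xi(t)\to x_*$ with
\[
 \lim_{t\uparrow T}\partial_d\rho(t,\xi(t))=\lim_{t\uparrow T}\partial_1u_1(t,\xi(t))=+\infty .
\]
\item[(ii)] The density extends continuously to $t=T$, and its spatial derivatives of all orders extend continuously to $([0,T]\times\overline\Omega)\setminus\{(T,x_*)\}$.
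\item[(iii)] Uniformly in $t\in[0,T]$, $|\rho(t,x)-\rho(t,y)|\le Cr\log^{240}(1/r)$ for $r=|x-y|\le\frac12$.
\end{enumerate}
\end{definition}

\begin{theorem}[Prescribed time and place]\label{thm:A}
Let $\bar\rho$ be a smooth solution on $[0,T]$ whose velocity satisfies
\begin{equation}\label{noturn}
 \int_0^T\|\nabla\bar u(t)\|_\infty\,dt<\frac\pi2 .
\end{equation}
Given $x_*\in\Omega$, $\delta>0$, $0\le\alpha<1$ and $0\le s<d/2+1$, there is a solution $\rho$ that blows up at $(T,x_*)$, has $\rho(T)=\bar\rho(T)$ outside $B_\delta(x_*)$, and satisfies
\[
 \|\rho(0)-\bar\rho(0)\|_{H^s}+\sup_{0\le t\le T}\|\rho(t)-\bar\rho(t)\|_{C^\alpha}<\delta .
\]
If $\bar\rho(0)\in C_c^\infty(\Omega)$, then $\rho(0)\in C_c^\infty(\Omega)$.
\end{theorem}

\begin{theorem}[Density]\label{thm:B}
Let $\Omega=\R^d$. For each $n$ there is $C_n$ with the following property. For every $T>0$ and every smooth solution $\bar\rho$ on $[0,T]$, there is a solution $\rho$ that blows up at time $T$, at some point, and satisfies
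\[
 \|\rho(0)-\bar\rho(0)\|_{H^n}\le C_n/T .
\]
If $\bar\rho(0)$ has compact support, so does $\rho(0)$. In particular, the data in $C_c^\infty(\R^d)$ with finite lifespan are dense in $H^n(\R^d)$ for every $n$.
\end{theorem}

\begin{theorem}[Unstable stratifications]\label{thm:C}
Let $\Omega$ be the torus or the channel, and let $\bar\rho=\bar\rho(x_d)$ be smooth with $\sup\bar\rho'>0$. For each $n$ there is $c>0$ such that, for all large $T$, some solution $\rho$ blows up at time $T$, at some point, and satisfies
\[
 \|\rho(0)-\bar\rho\|_{H^n}\le e^{-cT}.
\]
\end{theorem}

The proofs are completed in Sections~\ref{sec:first} and~\ref{sec:RT}.

Condition \eqref{noturn} holds for every smooth datum when $T$ is small, and for every $T$ when $\bar\rho$ is zero or stratified. Taking $\bar\rho=0$ gives blow-up from $C_c^\infty$ data, for instance on $\R^2$ and $\R^3$. On $\T^2$ with $\bar\rho=0$ and $x_*=0$, our solution is odd and $\xi\equiv0$. This case contains the theorems of Zheng \cite{Z} and Dai \cite{D}, with the additional conclusions (ii) and (iii).

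The local theory limits how far the three estimates can be improved. On $\R^d$ and $\T^d$ the lifespan is lower semicontinuous in $H^s$ for $s>d/2+1$, so the range of $s$ in Theorem~\ref{thm:A} is optimal apart from the endpoint. For $n>d/2+1$, data of size $\delta$ in $H^n$ have lifespan at least $c/\delta$, and perturbations of size $\delta$ of a smooth steady state have lifespan at least $c\log(1/\delta)$. Thus the rates in Theorems~\ref{thm:B} and~\ref{thm:C} have the best possible order.

We do not settle the endpoint $s=d/2+1$, the necessity of \eqref{noturn}, or density in all of $C^\infty(\T^d)$. We make no claim that the singularities are stable.

\subsection{The reversed equation and the ray identity}

Put $Vf=\PP(fe_d)=fe_d-\nabla p[f]$ and $H[f]=\nabla^2p[f]$. Then $\rho$ solves \eqref{ipm} exactly when $\sigma(t)=\rho(T-t)$ solves
\begin{equation}\label{rev}
 \partial_t\sigma+v\cdot\nabla\sigma=0,\qquad v=V\sigma .
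\end{equation}
From now on a \emph{solution} denoted by $\sigma$ is a solution of \eqref{rev}. We construct one that is singular at $t=0$ and smooth for $t>0$. Both equations are invariant under $\sigma\mapsto\lambda\sigma(\lambda t)$.

For a smooth solution let $D_t=\partial_t+v\cdot\nabla$, $M_{ij}=\partial_jv_i$ and $H=H[\sigma]$. Let $X(t,y)$ be the flow of $v$ with $X(0,y)=y$, and $F=\nabla_yX$. We have
\begin{equation}\label{basic}
 M=e_d\otimes\nabla\sigma-H,\qquad \tr H=\partial_d\sigma,\qquad D_t\nabla\sigma=-M^T\nabla\sigma .
\end{equation}
The linearized operator is
\[
 \cL\varrho=D_t\varrho+V\varrho\cdot\nabla\sigma .
\]
Given a unit vector $\nu$, define a wave vector $m$ and an amplitude $a$ by
\begin{equation}\label{ray}
 D_tm=-M^Tm,\quad m(0)=\nu,\qquad D_ta=-(U\cdot\nabla\sigma)\,a,\quad a(0)=1,
\end{equation}
where $\hm=m/|m|$ and $U=e_d-\hm_d\hm$. Note that $U\cdot m=0$. By \eqref{basic},
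\[
 D_t\log|m|=\hm\cdot H\hm-\hm_d\,\hm\cdot\nabla\sigma,\qquad
 D_t\log a=-\tr H+\hm_d\,\hm\cdot\nabla\sigma .
\]
The gradient amplitude $g=a|m|$ therefore obeys
\begin{equation}\label{rayid}
 D_t\log g=-(\tr H-\hm\cdot H\hm).
\end{equation}
This is the $d$-dimensional form of an identity in \cite{Z,D}. The right side is minus the trace of $H$ on $m^\perp$. Hence $H\ge-\Lambda I$ implies $D_t\log g\le(d-1)\Lambda$.

\subsection{The layers and the terminal density}

Fix even smooth bumps $\chi$ on $\R^d$ and $\psi$ on $\R$, with values in $[0,1]$, compactly supported in the open unit ball and equal to one on the ball of radius $\frac12$. For $h\ge2$ let $\psi_h$ be the $2\pi$-periodization of $\psi(h^2\theta)$. Its mean $\bar\psi_h$ is at most $h^{-2}/\pi$. Let $\Psi_h$ be the odd primitive of $(\psi_h-\bar\psi_h)/(1-\bar\psi_h)$. It is periodic, and
\begin{equation}\label{profile}
 \Psi_h'(0)=1,\qquad -h^{-2}\le\Psi_h'\le1,\qquad |\Psi_h^{(i)}|\le C_ih^{2i}.
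\end{equation}
We place the singular point at the origin. A \emph{layer} is a function
\begin{equation}\label{layer}
 \frac hk\,\chi(x/\ell)\,\Psi_h(k\nu\cdot x).
\end{equation}
Its $H^r$ norm is at most $C_rk^{2r}$ when $h^2\le k$ and $1\le1/\ell\le k$. To a small number $\ep$ we attach
\begin{equation}\label{scales}
 h_\ep=\ep^{-10},\quad k_\ep=\exp(\ep^{-1/24}),\quad \ell_\ep=\exp(-\ep^{-1/36}),\quad
 \nu_\ep=\cos\ep\,e_d+\sin\ep\,e_1 .
\end{equation}
In Theorem~\ref{thm:A} with $T=1$, the terminal density is explicit. It is $\bar\rho(1)$ plus the sum of the layers with parameters \eqref{scales} at $\ep_j$, where $\ep_{j+1}=\ep_j^{12}$. Only the first layer has a different width $\ell$.

Under \eqref{rev}, layer $j$ damps layer $j+1$ by a factor $\exp(-c/\ep_j)$ within time $\ep_j^8$. This beats every power of the frequency of layer $j+1$, so the solution becomes smooth at once. The difficulty is to control the exact solution at each stage. The usual energy estimate costs $\exp(C\int\|\nabla v\|_\infty dt)$, which is far larger than the damping. Proposition~\ref{prop:poly} replaces this cost by a polynomial.

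\subsection{Related work}

The local theory goes back to C\'ordoba, Gancedo and Orive \cite{CGO}. The cascade in which a nearly vertical layer amplifies and turns the next one is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. They obtained blow-up on $\R^2$ with a source, and \cite{ABC} obtained it on $\T^2$ with a source that is also smooth in time. Without a source, Dembski \cite{Dem} treated Lipschitz data in wedges, and Zheng \cite{Z} and Dai \cite{D} treated smooth odd data on $\T^2$. The last two papers are the closest to this one. To our knowledge, unforced blow-up from smooth finite-energy data was not known on $\R^d$ or in domains with boundary, and no density statement was available.

We take several ideas from this literature. The one-sided Hessian bound and the asymmetric profile originate in OpenAI's Euler construction \cite{O}, and were adapted to IPM in \cite{Z,D}. The identity \eqref{rayid}, the displacement argument in Lemma~\ref{lem:L2}, and the turning geometry in Lemma~\ref{lem:damp} also come from \cite{Z,D}. The splitting into phase means and oscillations follows those papers and Cheverry \cite{Ch}. Expansions of finite, slowly increasing depth, and smoothness away from the singular point, appear for Euler in \cite{ABC2}. Palasek \cite{P} solves a dyadic model backward from terminal data.

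The new ingredients are the nonlinear estimate of Proposition~\ref{prop:poly} and its use in a pure terminal value problem. They remove the need for Gevrey norms, symmetry and a special base solution. The induction can then start from any solution satisfying finitely many inequalities, and this is what yields Theorems~\ref{thm:B} and~\ref{thm:C}.

In the two-dimensional channel, Kiselev and Yao \cite{KY} showed that perturbations of any stratified state, small in $H^s$ with $s<2$, can grow without bound if they stay smooth. Theorem~\ref{thm:A} gives finite-time blow-up in the same topology. Banihashemi, Mohammadkhani and Nguyen \cite{BMN} proved stability when $\sup\bar\rho'<0$, under boundary compatibility conditions, and nonlinear instability when $\sup\bar\rho'>0$. Theorem~\ref{thm:C} upgrades their instability to blow-up. Like their proof, it uses the weighted hierarchy of Grenier \cite{G}.

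\subsection*{Organization and notation}

Section~\ref{sec:poly} proves the polynomial bounds, and Section~\ref{sec:layer} adds one layer to an exact solution. Section~\ref{sec:stage} closes the induction, and Section~\ref{sec:limit} passes to the limit. Sections~\ref{sec:first} and~\ref{sec:RT} supply the first stage for each theorem.

Set $s_0=d+3$. Fix a ball $\cB$ centered at $0\in\Omega$, with closure embedded in $\Omega$. Matrix norms are operator norms, and matrix inequalities refer to quadratic forms. Unless stated otherwise, constants depend only on $\Omega,\cB,\chi,\psi$ and the indicated orders. In particular they do not depend on $T$.

We use only the following standard facts. The projection $\PP$ is bounded on every $H^n(\Omega)$. By the energy method, smooth data have a unique smooth solution, which continues while its $H^{s_0}$ norm is bounded. The equation $\cL\varrho=f$ is uniquely solvable in both time directions. Finally, a family of approximate solutions that is bounded in $C_tH^{n+1}$, $n\ge s_0$, with residuals tending to zero in $C_tH^n$, is approached in $C_tH^n$ by the exact solutions with the same data.

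\section{Polynomial bounds under a one-sided pressure condition}\label{sec:poly}

\begin{definition}
Let $\Lambda\ge1$. A smooth solution on $[0,T]$ is \emph{$\Lambda$-controlled} if $H\ge-\Lambda I$ everywhere and, when $\partial\Omega\ne\emptyset$,
\begin{equation}\label{outer}
 |\nabla\sigma|+|\nabla v|\le\Lambda\quad\text{on }X(t,\Omega\setminus\cB),\qquad 0\le t\le T .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:L2}
Let $\cL\varrho=0$ on $[t_0,t_1]$, let $\lambda(t)\ge0$, and put
$A=1+(t_1-t_0)\|\nabla\sigma\|_{L^\infty_{t,x}}\exp\int_{t_0}^{t_1}\lambda$.
If $H\ge-\lambda I$, then $\|\varrho(t_1)\|_2\le A\|\varrho(t_0)\|_2$. If $H\le\lambda I$, then $\|\varrho(t_0)\|_2\le A\|\varrho(t_1)\|_2$.
\end{lemma}

\begin{proof}
Solve $D_t\eta-M\eta=V\varrho$ with $\eta(t_0)=0$. The field $\eta$ is a time integral of pushforwards of $V\varrho$ by volume-preserving diffeomorphisms of $\overline\Omega$. It is therefore divergence free and tangent to the boundary. Put $q=\varrho+\eta\cdot\nabla\sigma$. By \eqref{basic},
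\[
 D_tq=\cL\varrho=0,\qquad D_t\eta=-H\eta+qe_d-\nabla p[\varrho].
\]
Hence $\|q(t)\|_2=\|\varrho(t_0)\|_2$. Pairing the second equation with $\eta$ gives $\frac d{dt}\|\eta\|_2\le\lambda\|\eta\|_2+\|\varrho(t_0)\|_2$. Since $\varrho=q-\eta\cdot\nabla\sigma$, the first claim follows. For the second, take $\eta(t_1)=0$ and integrate backward.
\end{proof}

\begin{lemma}\label{lem:comm}
Let $b$ be smooth, bounded and Lipschitz, with compact support in $\Omega$ if $\partial\Omega\neq\emptyset$. For a derivative $\partial^I$ of order $n\ge1$,
\[
 \|b\,\partial^IVf-V(b\,\partial^If)\|_2\le C_n\|\nabla b\|_\infty\|f\|_{H^{n-1}} .
\]
\end{lemma}

\begin{proof}
With $p=p[f]$ we have $b\,\partial^IVf=b\,\partial^If\,e_d-\nabla(b\,\partial^Ip)+\partial^Ip\,\nabla b$. Thus
\[
 \PP(b\,\partial^IVf)-V(b\,\partial^If)=\PP(\partial^Ip\,\nabla b),
\]
which obeys the bound. Next write $\partial^I=\partial_i\partial^J$ and $w=\partial^JVf$, so that $\dv w=0$. The field
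\[
 \partial_i(bw)-e_i\dv(bw)=b\,\partial_iw+w\,\partial_ib-(w\cdot\nabla b)e_i
\]
is divergence free and vanishes near $\partial\Omega$, so $\PP$ fixes it. Therefore $\|(I-\PP)(b\,\partial_iw)\|_2\le2\|\nabla b\|_\infty\|w\|_2$.
\end{proof}

\begin{proposition}\label{prop:poly}
Let $\sigma$ be $\Lambda$-controlled on $[0,T]$, let $n\ge s_0$, and let
$K\ge\max\{2,e^{\Lambda T},\sup_t\|\sigma\|_{H^{s_0}}\}$. Then $\sup_t\|F\|_{W^{1,\infty}}\le K^C$, and the following hold.
\begin{enumerate}
\item[(a)] If $\|\sigma(0)\|_{H^n}\le K$, then $\sup_t\|\sigma\|_{H^n}\le K^{C_n}$.
\item[(b)] If $\|\sigma(0)\|_{H^{n+s_0}}\le K$, then $\sup_t\|F\|_{W^{n,\infty}}\le K^{C_n}$, and the solution of $\cL B=f$, $B(0)=0$, satisfies $\sup_t\|B\|_{H^i}\le K^{C_n}\sup_t\|f\|_{H^i}$ for $0\le i\le n$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1. The flow.}
Since $\sigma$ is transported, $\partial_tX=\sigma(0,y)e_d-\nabla p[\sigma](t,X)$. Differentiating $j\ge1$ times in $y$ gives
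\[
 \partial_t\partial^IX=-(H\circ X)\,\partial^IX+\partial^I\sigma(0)\,e_d+\dots,
\]
where the omitted terms are polynomials in derivatives of $H$ and of $X$ of order less than $j$. We have $H\ge-\Lambda I$, $e^{\Lambda T}\le K$ and $T\le K$. By induction on $j$, the norm $\|F\|_{W^{j-1,\infty}}$ is bounded by a polynomial in $K$ and the $W^{j-1,\infty}$ norms of $H$ and $\nabla\sigma(0)$. The same holds for $F^{-1}$, because $\det F=1$. This gives $\|F\|_{W^{1,\infty}}\le K^C$, and the bound on $F$ in (b) will follow from (a).

\textbf{Step 2. The differentiated equation.}
We prove (a) by induction from $n=s_0$. We then prove the bound on $B$ by induction from $i=0$, where it follows from Lemma~\ref{lem:L2} and Duhamel's formula. Let $w$ be $\sigma$ or $B$, and denote the current order by $n$ in both cases. For a word $I=(i_1,\dots,i_n)$, let $I[l\to j]$ be the word with $i_l$ replaced by $j$. Then
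\begin{equation}\label{diff}
 D_t\partial^Iw+\sum_{l,j}\partial_{i_l}v_j\,\partial^{I[l\to j]}w+\partial^IVw\cdot\nabla\sigma=R_I .
\end{equation}
If $w=\sigma$, then $R_I$ is a sum of products $\nabla^av\,\nabla^b\sigma$ with $a+b=n+1$ and $2\le a,b\le n-1$. Since $n>d+3$, the factor of lower order is bounded in $L^\infty$ by $C\|\sigma\|_{H^{n-1}}$. Hence $\|R_I\|_2\le C\|\sigma\|_{H^{n-1}}^2$. If $w=B$, then (a) gives $\|R_I\|_2\le\|f\|_{H^n}+K^C\|B\|_{H^{n-1}}$. In both cases it suffices to prove
\begin{equation}\label{goal}
 \sup_t\|\nabla^nw\|_2\le K^C\mathcal N,\qquad
 \mathcal N=\|w(0)\|_{H^n}+\sup_t\Bigl(\|w\|_{H^{n-1}}+\sum_I\|R_I\|_2\Bigr).
\end{equation}

\textbf{Step 3. Contraction with transported vectors.}
If $\partial\Omega=\emptyset$, put $\zeta=1$. Otherwise fix $\zeta\in C_c^\infty(\Omega)$ equal to one on $\cB$. Define vector fields $Z_i$ by $Z_i(t,X(t,y))=\zeta(y)F(t,y)e_i$. Then $D_tZ_i=MZ_i$, and $\|Z_i\|_{W^{1,\infty}}\le K^C$ by Step 1. For a word $J=(j_1,\dots,j_n)$ set
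\[
 w_J=\nabla^nw(Z_{j_1},\dots,Z_{j_n})=\sum_Ib_I\,\partial^Iw,\qquad b_I=\prod_l(Z_{j_l})_{i_l}.
\]
In $D_tw_J$, the terms with $D_tb_I$ cancel the double sum in \eqref{diff}. Therefore
\[
 \cL w_J=\sum_Ib_IR_I+\nabla\sigma\cdot\sum_I\bigl(V(b_I\partial^Iw)-b_I\partial^IVw\bigr).
\]
Lemmas~\ref{lem:comm} and~\ref{lem:L2} give $\|w_J\|_2\le K^C\mathcal N$. Where $\zeta=1$, the $Z_i$ form a basis whose inverse matrix is bounded by $K^C$. This proves \eqref{goal} if $\partial\Omega=\emptyset$. Otherwise it bounds $\nabla^nw$ in $L^2(X(t,\cB))$ by $K^C\mathcal N$.

\textbf{Step 4. The outer region.}
Let $O(t)$ be the $L^2$ norm of $\nabla^nw$ on $X(t,\Omega\setminus\cB)$. This region moves with the flow. By \eqref{diff}, \eqref{outer} and Step 3,
\[
 O'\le C\Lambda\|w\|_{H^n}+C\mathcal N\le C\Lambda\,(O+K^C\mathcal N).
\]
Gronwall's inequality costs $e^{C\Lambda T}\le K^C$, and \eqref{goal} follows.
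\end{proof}

\section{The conditional exact layer}\label{sec:layer}

Let $\sigma$ be a smooth solution on $[0,T]$. Fix a unit vector $\nu$ and numbers $h\ge2$, $\ell\le1$, $k\ge1/\ell$, with $B_{2\ell}(0)\subset\cB$. The expansion parameter is $\kappa=(k\ell)^{-1}$, and the \emph{tube} is the set $\{(t,X(t,y)):|y|\le\ell\}$. On the tube put $y=X(t)^{-1}(x)$ and $\phi=\nu\cdot y$, so that $D_t\phi=0$ and $\nabla\phi=m$. With the quantities in \eqref{ray}, define
\[
 G=h\,g\,\chi(y/\ell)\,\Psi_h'(k\phi),
\]
extended by zero outside the tube.

\begin{proposition}\label{prop:layer}
For $n\ge s_0$ and $0<\beta<1$ there are $n_*,C,Q$, depending on $n$ and $\beta$, with the following property. Suppose that, for some $\Gamma\ge h+T$, $0\le\varpi\le1$ and a continuous weight $0<W(t)\le1$:
\begin{enumerate}
\item[(L1)] $\sigma$ is $\Lambda$-controlled, and $e^{(\Lambda+2)T}\le k^{1/\beta}$;
\item[(L2)] $\|\sigma(t)\|_{H^{n_*}}+\|F(t)\|_{W^{n_*,\infty}}\le\Gamma$, and $g^2\le\Gamma W$ on the tube;
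\item[(L3)] $\cL$ has a right inverse $\mathcal S$ on smooth functions such that, for $0\le i\le n_*$,
\[
 \sup_tW^{-1}\|\mathcal Sf\|_{H^i}\le\Gamma\sup_tW^{-1}\|f\|_{H^i};
\]
\item[(L4)] $G\hm_d\ge-\varpi$;
\item[(L5)] $\kappa\le\min\{k^{-\beta},\Gamma^{-Q}\}$.
\end{enumerate}
Then there is a $(\Lambda+\varpi+\kappa^{1/2})$-controlled solution $\sigma'=\sigma+\Theta$ on $[0,T]$, with flow $X'$, such that $\|\sigma'(t)\|_{H^i}\le k^i$ for $1\le i\le n$ and
\begin{gather}
 |\nabla\Theta-G\hm|+|H[\Theta]-G\hm_d\,\hm\otimes\hm|\le\kappa^{1/2},\label{lead}\\
 |\Theta|+|V\Theta|+|X'-X|\le\Gamma^C/k,\label{small}\\
 |G-hg|\le\kappa^{1/2}\quad\text{at }X'(t,0),\text{ which lies in the tube}.\label{center}
\end{gather}
Moreover $\Theta=\Theta^{\rm osc}+\Theta^{\rm rest}$, where $\Theta^{\rm osc}$ is supported in the tube and, for $0\le i\le n$,
\begin{equation}\label{split}
 |\nabla^i\Theta^{\rm osc}|\le\Gamma^Ck^{i-1}g,\qquad
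 \|\nabla^i\Theta^{\rm rest}\|_\infty+\ell^{-d/2}\|\Theta^{\rm rest}\|_{H^i}\le\Gamma^C\kappa^2\ell^{1-i}.
\end{equation}
If $\mathcal Sf$ always vanishes at $t=0$, then $\Theta(0)$ is the layer \eqref{layer}.
\end{proposition}

\begin{proof}
Put $n'=n+d$. We use two large integers $D\ge d+3$ and $N$. They depend only on $n,\beta$ and are fixed in Step 5. Exponents denoted by $C$ may depend on $N$. The construction consists of finitely many operations, each losing finitely many derivatives. Derivative bounds are asserted for the finitely many orders that are needed, and $n_*$ is chosen to cover them. We choose $Q$ last, so that every power $\Gamma^C$ that occurs is at most $\kappa^{-1/2}\le k^{1/2}$.

\textbf{Step 1. Two classes of coefficients.}
Call a smooth function $b(t,x,\theta)$, $2\pi$-periodic in $\theta$, \emph{moderate} if $|(\ell\nabla)^i\partial_\theta^jb|\le\Gamma^{C}$ at each order. Write $\langle b\rangle$ for its mean in $\theta$. By (L2) and \eqref{ray}, the functions $m$, $|m|^{-1}$, $U$, $\nabla\sigma$ and $\nabla\log a$ are moderate. Composition with $X(t)^{\pm1}$ preserves moderateness, and $a\le\Gamma^CW^{1/2}$ on the tube. Define
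\begin{align*}
 \fA&=\{ab:\ b\text{ moderate and supported in the tube},\ \langle b\rangle=0\},\\
 \fB&=\{B(t,x):\ \|B(t)\|_{H^i}\le\Gamma^{C}W(t)\,\ell^{d/2-i}\text{ at each order }i\}.
\end{align*}
Elements of $\fB$ are moderate, by the inequality $\|f\|_\infty\le C\|f\|_2^{1/2}\|f\|_{H^d}^{1/2}$.

Both classes are stable under $\ell\nabla$ and under multiplication by moderate functions independent of $\theta$. The class $\fA$ is stable under $\partial_\theta^{\pm1}$, and $\fB$ is stable under $V$ and $\mathcal S$. A product of two elements of $\fA$ has its mean in $\fB$, because $a^2\le\Gamma^CW$ and the sections of the tube have volume $C\ell^d$. The rest of the product lies in $\fA$. Finally, for $Z\in\fA$ the solution of
\begin{equation}\label{osc}
 (D_t+U\cdot\nabla\sigma)A=Z,\qquad A(0)=0,
\end{equation}
lies in $\fA$, since $D_t(A/a)=Z/a$.

Write $A^\sharp(t,x)=A(t,x,k\phi(t,x))$. Then $D_t$ commutes with $\sharp$, and
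\[
 \ell\nabla(A^\sharp)=\bigl((\ell\nabla+\kappa^{-1}m\,\partial_\theta)A\bigr)^\sharp .
\]

\textbf{Step 2. Darcy's law for an oscillation.}
For $A\in\fA$ put $q_{-1}=0$ and $V_{-1}A=0$. Define $q_i,V_iA\in\fA$ recursively by
\[
 V_iA=\delta_{i0}Ae_d-\ell\nabla q_{i-1}-m\,\partial_\theta q_i,\qquad
 m\cdot\partial_\theta V_iA=-\ell\dv V_{i-1}A .
\]
The second equation prescribes $|m|^2\partial_\theta^2q_i$ as an element of $\fA$, and so determines $q_i$. In particular $V_0A=UA$. For $0\le j\le N$, the field $w=\sum_{i\le j}\kappa^i(V_iA)^\sharp$ satisfies
\[
 w=A^\sharp e_d-\nabla\Bigl(\ell\sum_{i\le j}\kappa^{i+1}q_i^\sharp\Bigr)+\kappa^{j+1}(\ell\nabla q_j)^\sharp,
 \qquad \ell\dv w=\kappa^j(\ell\dv V_jA)^\sharp .
\]
Let $\nabla\pi=(I-\PP)w$. For any constant $c$ we have $\|\nabla\pi\|_2^2=-\int(\pi-c)\dv w$. The Poincar\'e inequality for $\pi\circ X$ on $B_\ell(0)$ now gives $\|\nabla\pi\|_2\le C\ell\|F\|_\infty\|\dv w\|_2$. Applying $\PP$ to the formula for $w$, we obtain
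\begin{equation}\label{darcy}
 \Bigl\|V(A^\sharp)-\sum_{i\le j}\kappa^i(V_iA)^\sharp\Bigr\|_2\le\Gamma^C\kappa^j .
\end{equation}

\textbf{Step 3. The triangular system.}
Put $A_1=h\,a\,\chi(y/\ell)\Psi_h(\theta)$ and $B_1=0$. We seek $A_p\in\fA$ and $B_p\in\fB$ for $2\le p\le N$, and set
\[
 \Theta^a=\ell\sum_{p=1}^N\kappa^p(A_p^\sharp+B_p),\qquad
 v^a=\ell\sum_{p=1}^N\kappa^pv_p^\sharp,\qquad
 v_p=VB_p+\sum_{i=0}^{p-1}V_iA_{p-i}.
\]
In $\ell^{-1}[D_t\Theta^a+v^a\cdot(\nabla\sigma+\nabla\Theta^a)]$, the coefficient of $\kappa^p$ for $p\le N$ is
\[
 D_t(A_p+B_p)+v_p\cdot\nabla\sigma+\sum_{i+j=p}v_i\cdot\ell\nabla(A_j+B_j)+\sum_{i+j=p+1}(m\cdot v_i)\,\partial_\theta A_j .
\]
Since $m\cdot U=0$, we have $m\cdot v_1=0$, and $m\cdot v_p$ does not involve $A_p$. For $p=1$ the coefficient vanishes by \eqref{ray}. For $p\ge2$ it equals
\[
 (D_t+U\cdot\nabla\sigma)A_p+\cL B_p+(m\cdot VB_p)\,\partial_\theta A_1+Z_p,
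\]
where $Z_p\in\fA+\fB$ involves only lower orders. Take $B_p=-\mathcal S\langle Z_p\rangle$. Then let $A_p$ solve \eqref{osc} with $Z=\langle Z_p\rangle-Z_p-(m\cdot VB_p)\partial_\theta A_1\in\fA$. This cancels the coefficient.

By \eqref{darcy} with $j=N-p$, we have $\|V\Theta^a-v^a\|_2\le\Gamma^C\kappa^N$. Also $|\nabla\Theta^a|\le\Gamma^C$. Hence $\sigma^a=\sigma+\Theta^a$ has a residual
\begin{equation}\label{resid}
 \mathcal R=\partial_t\sigma^a+V\sigma^a\cdot\nabla\sigma^a,\qquad \|\mathcal R\|_2\le\Gamma^C\kappa^N .
\end{equation}
Since $\ell\kappa=1/k$, the $H^i$ norms of $\Theta^a$ and $v^a$ are at most $\Gamma^Ck^{i-1}$. In particular $\|\sigma^a\|_{H^{2n'}}\le k^{2n'}$. Interpolation between $L^2$ and $H^{2n'}$ gives
\begin{equation}\label{va}
 \|V\Theta^a-v^a\|_{H^{n'}}\le\Gamma^C\kappa^{N/2}k^{n'}\le k^{-D},
\end{equation}
provided that $\beta N/2\ge D+n'+1$.

\textbf{Step 4. Consequences of a small error.}
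Let $\sigma'$ be the smooth solution with $\sigma'(0)=\sigma^a(0)$, and put $E=\sigma'-\sigma^a$. Suppose that
\begin{equation}\label{boot}
 \|E(t)\|_{H^{n'}}\le k^{-D}\quad\text{for }0\le t\le\tau .
\end{equation}
We verify all the conclusions on $[0,\tau]$. Let $\Theta^{\rm osc}=\ell\sum_p\kappa^pA_p^\sharp$. The bounds \eqref{split} hold because $B_1=0$ and $k^{-D}\le\kappa^2\ell^{1+d/2}$. They imply $\|\sigma'\|_{H^i}\le k^i$. By \eqref{va},
\[
 \nabla\Theta=G\hm+O(\Gamma^C\kappa),\qquad \nabla V\Theta=G\,U\otimes\hm+O(\Gamma^C\kappa),
\]
and $H[\Theta]=e_d\otimes\nabla\Theta-\nabla V\Theta$ gives \eqref{lead}. In the same way,
\[
 |\Theta|+|V\Theta|\le\Gamma^C/k,\qquad |m\cdot V\Theta|\le\Gamma^C\kappa/k,
\]
where the last bound uses $m\cdot v_1=0$.

Write $X'(t,y)=X(t,Y(t,y))$. Then $\partial_tY=F^{-1}(t,Y)\,V\Theta(t,X')$. The path $t\mapsto Y(t,y)$ therefore has length at most $\Gamma^C/k\le\ell/2$, which proves \eqref{small}. At $X'(t,0)$ the cutoff equals one, and $\frac d{dt}\phi(t,X'(t,0))=m\cdot V\Theta$. Hence $|k\phi|\le\Gamma^C\kappa$ there, and \eqref{center} follows from \eqref{profile}.

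By (L4) and \eqref{lead}, $H[\sigma']\ge-(\Lambda+\varpi+\kappa^{1/2})I$. If $y\notin\cB$, then $|Y(t,y)|>\ell$, so $G$ vanishes at $X'(t,y)$. The values of $\nabla\sigma$ and $\nabla v$ at $X(t,Y)$ and at $X(t,y)$ differ by at most $\Gamma^C/k$. Thus $\sigma'$ satisfies \eqref{outer} with the constant $\Lambda+\kappa^{1/2}$.

\textbf{Step 5. Closing the bootstrap.}
On $[0,\tau]$ the solution $\sigma'$ is $(\Lambda+2)$-controlled. Apply Lemma~\ref{lem:L2} and Proposition~\ref{prop:poly}(a) to it, with $K=k^{2n'+1/\beta}$. We obtain an exponent $C_*\ge2n'$, depending on $n,\beta$ but \emph{not} on $D,N$, with two properties. First, $\|\sigma'\|_{H^{2n'}}\le k^{C_*}$. Second, the Duhamel operator of the linearization $\cL'$ at $\sigma'$ has norm at most $k^{C_*}$ on $C([0,\tau];L^2)$. Now fix integers
\[
 D\ge C_*+d+3,\qquad N\ge2(C_*+D+2)/\beta .
\]
The error solves $\cL'E=-\mathcal R+VE\cdot\nabla E$ with $E(0)=0$. By \eqref{resid} and \eqref{boot},
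\[
 \sup_t\|E\|_2\le k^{C_*}\Bigl(\Gamma^C\kappa^N+Ck^{-D}\sup_t\|E\|_2\Bigr).
\]
The last term is absorbed, so $\|E\|_2\le k^{C_*+1-\beta N}$. Since $\|E\|_{H^{2n'}}\le2k^{C_*}$, interpolation gives
\[
 \|E\|_{H^{n'}}\le Ck^{C_*+1/2-\beta N/2}\le\tfrac12k^{-D}.
\]
This improves \eqref{boot}. By continuity and the continuation criterion, $\sigma'$ exists and satisfies \eqref{boot} on $[0,T]$.

Finally, $A_p(0)=0$ for $p\ge2$. If also $B_p(0)=0$, then $\Theta(0)=k^{-1}A_1^\sharp(0)$, which is \eqref{layer}.
\end{proof}

\section{Quantitative damping and the stage induction}\label{sec:stage}

In Sections~\ref{sec:stage} and~\ref{sec:limit} we assume $T\ge1$. All smallness thresholds for $\ep$ are independent of $T$ and $\Lambda$.

\begin{definition}
A $\Lambda$-controlled solution on $[0,T]$ is \emph{$\ep$-primed} if
\begin{enumerate}
\item[(P1)] $\Lambda T\le\ep^{-1/4}$ and $\sup_t\|\sigma\|_{H^{s_0}}\le\exp(\ep^{-1/4})$;
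\item[(P2)] $|\nabla\sigma|+|H|\le\ep^{-11}$ everywhere;
\item[(P3)] $|\nabla\sigma-h_\ep\nu_\ep|+|H-h_\ep\cos\ep\,\nu_\ep\otimes\nu_\ep|\le\ep^{-3}$ at $X(t,0)$, for $0\le t\le\ep^8$.
\end{enumerate}
\end{definition}

\begin{lemma}[A layer primes the solution]\label{lem:prime}
In Proposition~\ref{prop:layer} take $(h,k,\nu)=(h_\ep,k_\ep,\nu_\ep)$ with $\ep$ small. Assume that $(\Lambda+2)T\le\ep^{-1/4}$, that $|\nabla\sigma|+|H|\le\ep^{-11/12}$ everywhere, and that $g\le\ep^{-1/2}$ on the tube. Then $\sigma'$ is $\ep$-primed, and it satisfies (P2) and (P3) with the right sides halved.
\end{lemma}

\begin{proof}
Condition (P1) holds because $\|\sigma'\|_{H^{s_0}}\le k_\ep^{s_0}$. By \eqref{lead}, the left side of (P2) is at most $3\ep^{-21/2}$. By \eqref{ray} and \eqref{rayid}, $|D_t\hm|+|D_t\log g|\le C\ep^{-11/12}$. For $t\le\ep^8$ this gives $|\hm-\nu_\ep|+|g-1|\le C\ep^{8-11/12}$. By \eqref{lead} and \eqref{center}, the left side of (P3) is therefore at most $C\ep^{-2-11/12}$.
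\end{proof}

\begin{lemma}[A primed solution damps the next layer]\label{lem:damp}
Let $\sigma$ be $\ep$-primed with $\ep$ small, and put $\ep'=\ep^{12}$. Start the ray \eqref{ray} at $\nu_{\ep'}$, and take $\ell=\ell_{\ep'}$. There is $t_1\le\ep^8$ such that, on the tube,
\[
 m_d>0\ \text{ and }\ g\le2\quad\text{for }t\le t_1,\qquad
 g\le\exp(-1/(4\ep))\quad\text{for }t\ge t_1 .
\]
\end{lemma}

\begin{proof}
Write $h=h_\ep$, $\nu=\nu_\ep$ and $\nu^\perp=\sin\ep\,e_d-\cos\ep\,e_1$, so that $e_d=\cos\ep\,\nu+\sin\ep\,\nu^\perp$. We have $\ell=\exp(-\ep^{-1/3})$, whereas $F$, $\nabla^2\sigma$ and $\nabla H$ are bounded by $\exp(C\ep^{-1/4})$. Hence (P3) holds, with right side $2\ep^{-3}$, along every trajectory in the tube. For $t\le\ep^8$, \eqref{basic} then gives
\[
 M=h\sin\ep\,\nu^\perp\otimes\nu+O(\ep^{-3}).
\]
Without the error term, the ray starting from $e_d$ is
\[
 \bar m=\sin\ep\,\nu^\perp+z\nu,\qquad z(t)=\cos\ep-ht\sin^2\ep .
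\]
Define $t_1$ by $z(t_1)=\ep$; then $t_1\le\ep^8$. On $[0,t_1]$ the model propagator $I-(t-t')h\sin\ep\,\nu\otimes\nu^\perp$ has norm at most $2/\ep$. Duhamel's formula gives
\[
 \sup|m-\bar m|\le2\ep^{-1}\bigl(\ep^{12}+C\ep^5\sup|m|\bigr),
\]
so $|m-\bar m|\le C\ep^4$. In particular $m_d\ge\ep\cos\ep-C\ep^4>0$. Since $z\ge\ep$,
\[
 1-(\hm\cdot\nu)^2\ge\frac{(m\cdot\nu^\perp)^2}{|m|^2}\ge(1-o(1))\frac{\sin^2\ep}{2z^2}.
\]
By \eqref{rayid}, $D_t\log g=-h\cos\ep\,(1-(\hm\cdot\nu)^2)+O(\ep^{-3})$. Changing variables from $t$ to $z$,
\[
 \log g(t_1)\le-(1-o(1))\int_\ep^{\cos\ep}\frac{dz}{2z^2}+C\ep^5\le-\frac1{3\ep}.
\]
The remaining claims follow from $D_t\log g\le(d-1)\Lambda$ and (P1).
\end{proof}

\begin{proposition}[One stage]\label{prop:stage}
For every $n\ge s_0$ there are $r(n)$ and $\ep(n)>0$ with the following property. Let $\sigma$ be $\ep$-primed, with
\begin{equation}\label{start}
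 \ep\le\ep(n),\qquad \|\sigma(0)\|_{H^{r(n)}}\le\exp(\ep^{-1/4}).
\end{equation}
Put $\ep'=\ep^{12}$, and let $h,k,\ell,\nu$ be the parameters \eqref{scales} at $\ep'$. Let $\sigma'=\sigma+\Theta$ be the solution for which $\Theta(0)$ is the layer \eqref{layer}. Then $\sigma'$ exists on $[0,T]$, is $(\Lambda+\ep')$-controlled and $\ep'$-primed, and satisfies \eqref{start} with $\ep'$ in place of $\ep$. Moreover,
\begin{gather}
 H[\Theta]\ge-\ep'I,\qquad |\nabla\Theta|\le3h,\qquad |\Theta|+|V\Theta|+|X'-X|\le k^{-1/2},\label{stage1}\\
 \|\Theta(t)\|_{H^n}\le1/k\ \ \text{for }t\ge\ep^8,\qquad
 |\nabla^i\Theta|\le1/k\ \ \text{off the tube, for }i\le n .\label{stage2}
\end{gather}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:layer} with $\beta=\frac12$ and $W=1$, and put $r(n)=n_*+s_0$. Let $\mathcal S$ be the inverse with zero data at $t=0$. Proposition~\ref{prop:poly} and Lemma~\ref{lem:damp} give (L2) and (L3) with $\log\Gamma=C_n\ep^{-1/4}$. The other scales are
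\[
 \log(1/\ell)=\ep^{-1/3},\qquad \log k=\ep^{-1/2},
\]
so (L1) and (L5) hold for small $\ep$. For $t\le t_1$ we have $\hm_d>0$ and $G\ge-2/h$, by \eqref{profile}. For $t\ge t_1$ we have $|G|\le h\exp(-1/(4\ep))\le2/h$. Thus (L4) holds with $\varpi=2/h$, and $\varpi+\kappa^{1/2}\le\ep'$.

Since $\ep^{-11}=(\ep')^{-11/12}$, Lemma~\ref{lem:prime} shows that $\sigma'$ is $\ep'$-primed. The bound $\|\Theta(0)\|_{H^r}\le C_rk^{2r}$ preserves \eqref{start}. The estimates \eqref{stage1} follow from \eqref{lead} and \eqref{small}. Finally, \eqref{stage2} follows from \eqref{split}, because
\[
 \Gamma^Ck^{n}\exp(-1/(4\ep))+\Gamma^Ck^{-2}\ell^{-n-2}\le1/k
\]
for small $\ep$.
\end{proof}

\section{The limiting solution and finite-time blow-up}\label{sec:limit}

Let $\sigma_1$ be $\ep_1$-primed and satisfy \eqref{start} for some $n\ge s_0$. Proposition~\ref{prop:stage} can then be iterated. It produces $\ep_j$-primed solutions $\sigma_j=\sigma_{j-1}+\Theta_j$ on $[0,T]$, with $\ep_{j+1}=\ep_j^{12}$ and flows $X_j$. Write $h_j,k_j,\ell_j,\nu_j$ for the parameters \eqref{scales} at $\ep_j$.

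\begin{proposition}\label{prop:limit}
The $\sigma_j$ converge uniformly to a function $\sigma$, and the convergence holds in every $H^i$, locally uniformly for $t>0$. The function $\rho(t)=\sigma(T-t)$ solves \eqref{ipm} and blows up at $(T,0)$. It satisfies
\begin{equation}\label{close}
 \|\rho(0)-\sigma_1(T)\|_{H^n}\le\frac2{k_2},\qquad
 \sup_t\|\sigma-\sigma_1\|_{C^\alpha}\le C\sum_{j\ge2}h_jk_j^{-(1-\alpha)/2}\quad(0\le\alpha<1).
\end{equation}
If $\sigma_1(0)\in C_c^\infty(\Omega)$, then $\rho(0)\in C_c^\infty(\Omega)$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Convergence and regularity.}
By \eqref{stage1}, the densities, velocities and flows converge uniformly. The bounds \eqref{close} follow from \eqref{stage2}, \eqref{stage1} and interpolation.

For every $r$ we have $\|\sigma_j(0)\|_{H^r}\le\|\sigma_1(0)\|_{H^r}+C_rk_j^{2r}$, which is below $\exp(\ep_j^{-1/4})$ for large $j$. Hence \eqref{start} holds at any given order once $j$ is large. By uniqueness, $\Theta_j$ does not depend on the order at which Proposition~\ref{prop:stage} is applied. So \eqref{stage2} holds at every order for all large $j$. It follows that $\sigma_j\to\sigma$ in $C([t_0,T];H^i)$ for all $i$ and all $t_0>0$. Thus $\sigma$ is a smooth solution on $(0,T]$.

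The velocities are uniformly bounded. The part of the $j$th tube with $t\le\ep_{j-1}^8$ therefore shrinks to the point $(0,0)$. By \eqref{stage2}, all spatial derivatives converge uniformly on compact sets that avoid this point. This gives Definition~\ref{def:blow}(ii).

For (iii), note that $h_j=(\log k_j)^{240}$ and
\[
 |\Theta_j(t,x)-\Theta_j(t,y)|\le C\min\{h_jr,\,k_j^{-1/2}\},\qquad r=|x-y| .
\]
Use the first bound when $k_j\le r^{-2}$, and the second otherwise. The sum over $j$ is at most $Cr\log^{240}(1/r)$.

If $\sigma_1(0)$ has compact support in $\Omega$, then all $\sigma_j(0)$ are supported in one compact subset. Since the velocities are bounded, $\sigma(t_0)$ has compact support in $\Omega$ for small $t_0>0$. The smooth flow on $[t_0,T]$ preserves this property.

\textbf{Step 2. Divergence of the two components.}
The curves $X_j(\cdot,0)$ converge to a trajectory $\xi$ of $V\sigma$ with $\xi(0)=0$, and $|\xi(t)-X_j(t,0)|\le2k_{j+1}^{-1/2}$. By (P1), $|\nabla H[\sigma_j]|\le C\exp(\ep_j^{-1/4})$, which is much smaller than $k_{j+1}^{1/2}$. By \eqref{stage1}, $H[\sigma]\ge H[\sigma_j]-I$ for $t>0$. For large $j$, (P3) therefore gives
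\[
 H[\sigma](t,\xi(t))\ge h_j\cos\ep_j\,\nu_j\otimes\nu_j-2\ep_j^{-3}I,\qquad 0<t\le\ep_j^8 .
\]
At corresponding times, $\partial_d\rho=\tr H[\sigma]$ and $\partial_1u_1=H[\sigma]_{11}$. On the whole interval $(0,\ep_j^8]$ these are at least $\ep_j^{-10}/2$ and $\ep_j^{-8}/2$, respectively. Letting $j\to\infty$ proves (i).
\end{proof}

\section{The first stage: prescribed singularities and density}\label{sec:first}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Condition \eqref{noturn} is scale invariant. After rescaling, translating and changing $\delta$, we may take $T=1$ and $x_*=0$. The reversed background $\bar\sigma(t)=\bar\rho(1-t)$ is $\Lambda$-controlled for some $\Lambda$. In this proof constants may depend on $\bar\sigma$.

Fix $\beta\in(0,1)$ with $s<1+(1-\beta)d/2$. Apply Proposition~\ref{prop:layer} to $\bar\sigma$ with $n=s_0$, $W=1$ and
\[
 (h,k,\nu)=(h_\ep,k_\ep,\nu_\ep),\qquad \ell=k^{\beta-1},
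\]
so that $\kappa=k^{-\beta}$. Let $\mathcal S$ be the inverse with zero data at $t=0$. By \eqref{rayid} we have $g\le C$. Hence (L2) and (L3) hold with $\Gamma=Ch$, and (L1) and (L5) hold for small $\ep$.

Since $|D_t\hm|\le|M|$, the angle between $\hm$ and $e_d$ never exceeds $\ep+\int_0^1\|\nabla\bar u\|_\infty dt$. For small $\ep$ this is less than $\pi/2$. Thus $\hm_d>0$, and (L4) holds with $\varpi=C/h$.

The resulting solution $\sigma_1=\bar\sigma+\Theta_1$ is $\ep$-primed, by Lemma~\ref{lem:prime}. It satisfies \eqref{start} because $\Theta_1(0)$ is the layer \eqref{layer}. By \eqref{split}, $\|\Theta_1\|_{H^i}\le\Gamma^C\ell^{d/2}k^{i-1}$ for $0\le i\le s_0$. Interpolation gives
\[
 \|\Theta_1(t)\|_{H^s}\le\Gamma^Ck^{s-1-(1-\beta)d/2},\qquad
 \|\Theta_1(t)\|_{C^\alpha}\le\Gamma^Ck^{\alpha-1}.
\]
Both bounds tend to zero with $\ep$, since $\Gamma$ is polynomial in $\log k$. So do the right sides of \eqref{close}, and the widths of all the layers. Proposition~\ref{prop:limit} completes the proof.
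\end{proof}

When $\Omega=\T^d$ or $\R^d$ and $\bar\rho=0$, every layer is odd. Then every $\sigma_j$ is odd and $\xi\equiv0$, as stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume $n\ge s_0$. Fix, once and for all, a sequence $\sigma_j$ on $[0,1]$ given by the preceding proof with zero background. By Proposition~\ref{prop:limit},
\[
 C_n:=2+\sup_j\|\sigma_j(1)\|_{H^n}<\infty .
\]
The $\sigma_j$ are controlled with a common constant. They satisfy (P2) and (P3) with halved right sides. By Propositions~\ref{prop:layer} and~\ref{prop:limit}, $\sup_t\|\sigma_j\|_{H^{s_0}}$ and $\|\sigma_j(0)\|_{H^{r(n)}}$ are bounded by a fixed power of $k_j$ for large $j$.

Given $\bar\rho$ and $z\in\R^d$, put $\bar\sigma^z(t,x)=T\bar\rho(T(1-t),x-z)$. This is a solution on $[0,1]$, and its norms do not depend on $z$. Choose $j$ so large that $\ep_j\le\ep(n)$ and that, for every $z$, the sum $\sigma_j+\bar\sigma^z$ satisfies (P1), (P2) and \eqref{start} at $\ep_j$ with a factor $\frac34$ to spare.

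With $j$ fixed, let $|z|\to\infty$. The residual of the sum is
\[
 V\sigma_j\cdot\nabla\bar\sigma^z+V\bar\sigma^z\cdot\nabla\sigma_j .
\]
It tends to zero in $C([0,1];H^n)$, because each factor ranges over a compact subset of $H^n$ before translation. For large $|z|$, the solution $\tilde\sigma$ with datum $\sigma_j(0)+\bar\sigma^z(0)$ therefore exists on $[0,1]$, and
\[
 \sup_t\|\tilde\sigma-\sigma_j-\bar\sigma^z\|_{H^n}\to0 .
\]
Also $\nabla\bar\sigma^z$, $V\bar\sigma^z$ and $H[\bar\sigma^z]$ tend to zero locally uniformly. Hence the trajectory of the origin under $\tilde\sigma$ tends to $X_j(\cdot,0)$, and (P3) holds for $\tilde\sigma$ when $|z|$ is large.

Thus $\tilde\sigma$ is $\ep_j$-primed and satisfies \eqref{start}. Applying Proposition~\ref{prop:limit} to it gives a limit $\sigma$ with $\|\sigma(1)-\bar\sigma^z(1)\|_{H^n}\le C_n$. The required solution is
\[
 \rho(t,x)=T^{-1}\sigma(1-t/T,\,x+z).
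\]
If $\bar\rho(0)$ has compact support, so does $\tilde\sigma(0)$, and hence so does $\rho(0)$.

For the last assertion, take any $\rho_0\in C_c^\infty(\R^d)$. Either its lifespan is finite, or its solution is global and the first assertion applies with $T\to\infty$. Since $C_c^\infty$ is dense in $H^n$, the result follows.
\end{proof}

\section{Blow-up near unstable stratifications}\label{sec:RT}

Let $\Omega$ be the torus or the channel, and write $\bar\sigma=\bar\rho$. On the torus, adding a constant to the density only superimposes a uniform translation, so we assume that $\bar\sigma$ has zero mean. Then $V\bar\sigma=0$ and $H[\bar\sigma]=\bar\sigma'e_d\otimes e_d$ in both domains. After translating and rescaling, the origin is an interior point and
\[
 \bar\sigma'(0)=1,\qquad \sup\bar\sigma'\le1.1 .
\]
For every $T$, the solution $\bar\sigma$ is $\Lambda_0$-controlled with $\Lambda_0=1+\|\bar\sigma'\|_\infty$. Constants in this section may depend on $\bar\sigma$.

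We build a primed solution from two layers, both damped by the background. The first is a vertical shear. It turns the second away from the vertical, where there would be no damping. Solving for the phase means from $t=0$ would cost $e^{\Lambda_0T}$, so we solve for them from $t=T$ instead.

\subsection{A weighted inverse}

\begin{lemma}\label{lem:RT}
Let $\sigma$ be a smooth solution on $[0,T]$ such that
\begin{equation}\label{near}
 |\nabla(\sigma-\bar\sigma)|+|\nabla v|\le\omega(t):=20e^{-t}+1/T .
\end{equation}
Let $K\ge2+T+\sup_t\|\sigma\|_{H^{n+s_0}}$ and $W(t)=e^{-3t/2}$. Then $|F|\le C$ and $\|F\|_{W^{n,\infty}}\le K^{C_n}$. The solution of $\cL B=f$, $B(T)=0$, satisfies
\[
 \sup_tW^{-1}\|B\|_{H^i}\le K^{C_n}\sup_tW^{-1}\|f\|_{H^i},\qquad 0\le i\le n .
\]
\end{lemma}

\begin{proof}
We have $\int_0^T\omega\le21$. The bounds on $F$ follow by differentiating $\partial_tX=v\circ X$ and inducting on the order.

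By \eqref{basic}, $H\le(1.1+\omega)I$, and $|\nabla\sigma|\le C$. The second half of Lemma~\ref{lem:L2} gives
\begin{equation}\label{back}
 \|B(t)\|_2\le C\int_t^Te^{1.2(t'-t)}\|f(t')\|_2\,dt' .
\end{equation}
Since $1.2<3/2$, this proves the case $i=0$.

For $i\ge1$, let $E_{i,j}$ be the sum of $\|\partial^IB\|_2$ over words of length $i$ with exactly $j$ vertical derivatives. Put
\[
 E_i=\sum_jE_{i,j},\qquad \Phi=\|f\|_{H^i}+K^C\|B\|_{H^{i-1}}+\omega E_i .
\]
Horizontal derivatives commute with $V$. If $j=0$, then \eqref{diff} gives $\|\cL\partial^IB\|_2\le C\Phi$, and \eqref{back} applies to $\partial^IB$.

If $j\ge1$, set $b=(VB)_d$. By \eqref{diff} and \eqref{near},
\[
 \|D_t\partial^IB\|_2\le C\|\partial^Ib\|_2+C\Phi .
\]
With $\Delta'$ the horizontal Laplacian, Darcy's law gives
\[
 \partial_db=-\sum_{l<d}\partial_l(VB)_l,\qquad \partial_d^2b=\Delta'(B-b).
\]
Using these identities repeatedly, we get $\|\partial^Ib\|_2\le C\sum_{j'<j}E_{i,j'}$. Induction on $j$ now yields
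\[
 E_i(t)\le C\int_t^Te^{1.2(t'-t)}\Phi(t')\,dt' .
\]
Gronwall's inequality for $e^{1.2t}E_i(t)$ removes the term $\omega E_i$ from $\Phi$ at a bounded cost. Induction on $i$ completes the proof.
\end{proof}

\subsection{The two preparatory layers}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Assume $n\ge s_0$. We use Proposition~\ref{prop:layer} twice, with the weight and the inverse of Lemma~\ref{lem:RT}. The constants for the \emph{second} use are fixed first. Let $n_*,C_1,Q$ be the constants of that proposition for the order $n_1=\max\{n,r(n)\}$ and for
\[
 \beta_1=\frac1{2n(\Lambda_0+3)} .
\]
We may assume $n_*\ge n$. Put
\[
 k_0=e^{\mu T},\qquad k_1=e^{T/(2n)},\qquad \ell_1=k_0^{-s_0-1},\qquad \ep=(T/(2n))^{-24},
\]
so that $k_1=k_\ep$. The number $\mu\in(0,\frac1{2n})$ is chosen in Step 2, independently of $T$. Then $T$ is taken large.

\textbf{Step 1. The shear layer.}
Apply Proposition~\ref{prop:layer} to $\bar\sigma$ at the order $n_*+s_0$, with
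\[
 h=3,\quad \nu=e_1,\quad \ell=T^{-2},\quad k=k_0,\quad \beta=\mu/(\Lambda_0+2).
\]
Here $m=e_1$, so (L4) holds with $\varpi=0$. On the tube $g=\exp(-t\bar\sigma'(x_d))\le2e^{-t}$. By Lemma~\ref{lem:RT}, the other hypotheses hold with $\Gamma$ a fixed power of $T$.

We obtain a $(\Lambda_0+1)$-controlled solution $\sigma_0$ with $\|\sigma_0\|_{H^i}\le k_0^i$ for $1\le i\le n_*+s_0$. By \eqref{lead} it satisfies \eqref{near}. By \eqref{split},
\begin{equation}\label{RT0}
 \|\sigma_0(T)-\bar\sigma\|_{H^n}\le T^C\bigl(k_0^ne^{-T}+k_0^{-2}\bigr)\le e^{-cT}.
\end{equation}
Let $X_0$ be its flow. By \eqref{lead}--\eqref{center}, at $X_0(t,0)$ we have
\begin{equation}\label{shear}
 \nabla V\sigma_0=3e^{-t}e_d\otimes e_1+O(k_0^{-1/4}),\qquad H[\sigma_0]=e_d\otimes e_d+O(k_0^{-1/4}).
\end{equation}
Since $|F|\le C$ and $\|\sigma_0\|_{H^{s_0}}\le k_0^{s_0}$, the same holds at $X_0(t,y)$ for $|y|\le\ell_1$.

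\textbf{Step 2. The priming layer.}
Consider the ray of $\sigma_0$ starting from $\nu_\ep$, on the tube of width $\ell_1$. By \eqref{shear} and \eqref{rayid}, uniformly on $[0,T]$ as $T\to\infty$,
\[
 m=e_d-3(1-e^{-t})e_1+o(1),\qquad D_t\log g=-(1-\hm_d^2)+O(k_0^{-1/4}).
\]
Thus $m_d>0$ throughout, and $\hm_d^2\le\frac15$ for $t\ge2$. It follows that $g\le2$ and $g\le Ce^{-3t/4}$. In particular $g^2\le CW$.

Apply Proposition~\ref{prop:layer} to $\sigma_0$ at the order $n_1$, with parameters $h_\ep,k_1,\ell_1,\nu_\ep,\beta_1$. Condition (L1) holds by the choice of $\beta_1$, and (L4) holds with $\varpi=2/h_\ep$. By Lemma~\ref{lem:RT}, (L2) and (L3) hold for large $T$ with $\Gamma=k_0^{C'}$, where $C'$ depends on $n_*$ but not on $\mu$. Choose $\mu$ so small that
\[
 \Gamma^{C_1+Q}\,\ell_1^{-n-2}\le k_1^{1/4}.
\]
Then (L5) holds, and we obtain a solution $\sigma_1$. By \eqref{split},
\begin{equation}\label{RT1}
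 \|\sigma_1(T)-\sigma_0(T)\|_{H^n}\le C\,\Gamma^{C_1}\bigl(k_1^{n-1}e^{-3T/4}+k_1^{-2}\ell_1^{-n-2}\bigr)\le e^{-cT}.
\end{equation}

\textbf{Step 3. The cascade.}
We have $\ep^{-1/4}=(T/(2n))^6$, which exceeds $(\Lambda_0+3)T$ for large $T$. By \eqref{near}, $\nabla\sigma_0$ and $H[\sigma_0]$ are bounded independently of $T$. Lemma~\ref{lem:prime} therefore shows that $\sigma_1$ is $\ep$-primed. It satisfies \eqref{start}, because $\|\sigma_1(0)\|_{H^{r(n)}}\le k_1^{n_1}$ and $\ep(n)$ does not depend on $T$.

Proposition~\ref{prop:limit} now gives a solution $\rho$ that blows up at $(T,0)$, with
\[
 \|\rho(0)-\sigma_1(T)\|_{H^n}\le2\exp(-\ep^{-1/2}).
\]
Together with \eqref{RT0} and \eqref{RT1}, this gives $\|\rho(0)-\bar\rho\|_{H^n}\le e^{-cT}$ after decreasing $c$.
\end{proof}

\end{document}
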